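\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{{\hfill $\Box$}\medskip}

\begin{document}

\title{\bf Convergence of dimensional renormalization\\
for planar non-commutative Yang-Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the minimal subtraction beta function of four dimensional Yang-Mills theory has a non-zero radius of convergence in the planar sector of the Moyal space, that is in the 't Hooft limit. The same holds at each order in $1/N^2$, and for the planar anomalous dimensions of local operators. We also sum the dimensionally regularized planar series of the Wilsonian effective action and remove the regularization. The limit is asymptotically free and satisfies the Slavnov-Taylor identities exactly.
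\end{abstract}

\section{Introduction and motivation}

Quantum field theory on non-commutative spaces (see \cite{connes,DN}) was expected to behave better at short distances than ordinary field theory. On the Moyal space the outcome depends on the topology of the graphs. The planar ones diverge exactly as before \cite{filk}, while the non-planar ones mix ultraviolet and infrared scales \cite{MRS}. For the scalar $\Phi^{\star 4}_4$ model, Grosse and Wulkenhaar removed this mixing with a harmonic term \cite{GW}.

Gurau and Tanas\u a \cite{GT} renormalized that model dimensionally, starting from its parametric representation \cite{GR}. They showed that only planar graphs with one broken face are primitively divergent. The main virtue of this scheme is that it preserves gauge invariance, and they named gauge theories as a further target.

The number of planar graphs grows only exponentially with the order \cite{KNN}. One may therefore ask whether the dimensional renormalization of a planar gauge theory is a convergent procedure. Counting graphs does not settle this, because a single renormalized graph with $l$ loops can be of size $l!$. These contributions are the renormalons \cite{dCR,beneke}. It is an old conjecture that they are absent from the renormalization group functions of the minimal subtraction (MS) scheme, see \cite{beneke,DM}. In the planar limit one then expects these functions to converge. For Yang-Mills theory the evidence comes from the first five orders \cite{BCK} and from expansions at a large number of flavours \cite{PMP,gracey}. We know of no exponential bound valid at all orders.

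In this paper we prove the conjecture for pure Yang-Mills theory in the planar limit. Our results are the following.
\begin{itemize}
\item The $l$ loop coefficient of the planar MS beta function is at most $(\mathrm{const})^l$. All the terms of the $1/N^2$ expansion converge in one common disk (Theorem \ref{thm:beta}).
\item The planar anomalous dimensions of local operators converge (Theorem \ref{thm:op}). So does the planar beta function of the $\Phi^{\star4}_4$ model without harmonic term (Proposition \ref{prop:scalar}).
\item For $D<4$ the planar series of the effective action converges. Its sum can be continued to a domain of couplings independent of $D$, and has a limit as $D\to4$. This limit is a gauge invariant, asymptotically free trajectory of the renormalization group, with no ultraviolet cutoff (Theorem \ref{thm:four}).
\end{itemize}

The closest earlier works are those of 't Hooft \cite{tH82,tH83}, who summed asymptotically free planar theories in which all particles are massive, and of Rivasseau \cite{riv} on the wrong sign planar $\phi^4_4$ model. They do not cover massless gauge fields or minimal subtraction. Convergent expansions have produced non-trivial fixed points for planar graphs \cite{felder} and for fermions \cite{GMR}, with modified propagators in integer dimension.

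We borrow several tools. Reading MS functions from critical exponents is the standard device of large flavour computations \cite{gracey}. We use the flow equation of Polchinski \cite{pol}, whose planar form is discussed in \cite{BGI}, with a norm in the number of legs similar to that of \cite{duch}. The master equation with a cutoff comes from \cite{ell,costello}.

Our main new ingredient is a Banach space of parametric integrals on which the flow acts in complex dimension, vector indices included. In this space the master equation leaves a single coupling. Renormalons are produced by the running of that coupling, so we go to the fixed point in dimension $4-\e$, where it does not run. The implicit function theorem applies there, and the fixed point determines the whole MS beta function.

Section \ref{sec:model} defines the model and its effective action. Section \ref{sec:par} contains the estimates. In section \ref{sec:red} we use gauge invariance to reduce the flow. The theorems are proved in section \ref{sec:conv}, and section \ref{sec:concl} discusses what they leave open.

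\section{The non-commutative model}
\label{sec:model}

\subsection{Fields and planar graphs}

The fields $\Phi=(A_\mu,c,K_\mu,L)$ are the gauge field, the ghost and the sources of their BRS variations. They are traceless $N\times N$ matrices with ghost numbers $0,1,-1,-2$. We assign them the dimensions $1,1,2,2$. Let $\tau=N^{-1}\mathrm{tr}$ and $D=4-\e$. The weight of a configuration is $e^{-N^2\Sigma}$, with
\begin{equation}
\Sigma(\Phi;g)=\int d^Dx\;\tau\Big(\tfrac14F_{\mu\nu}F_{\mu\nu}
+K_\mu(\partial_\mu c-ig[A_\mu,c])+igLc^2\Big)
\end{equation}
and $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu-ig[A_\mu,A_\nu]$. We write $\Sigma=\Sigma_2+g\Sigma_3+g^2\Sigma_4$ and $\Sigma_2=\Sigma_A+\Sigma_c$, where $\Sigma_c=\int\tau(K_\mu\partial_\mu c)$. The signs due to Grassmann statistics are the usual ones and play no role in the estimates.

The antibracket $(\,,)$ pairs $A$ with $K$ and $c$ with $L$, and $(\Sigma,\Sigma)=0$. The linearized BRS operator $\delta_0=(\Sigma_2,\cdot)$ acts, up to signs, by
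\[
A_\mu\mapsto\partial_\mu c,\qquad
K_\mu\mapsto\partial^2A_\mu-\partial_\mu\partial_\nu A_\nu,\qquad
L\mapsto\partial_\mu K_\mu,\qquad c\mapsto0 .
\]
It preserves the number of fields and raises the dimension by one.

Put $\kappa=N^{-2}$. The contraction of two fields $\zeta$ has the colour structure
\begin{equation}
\label{colour}
\tau(X\zeta Y\zeta)\to\tau(X)\tau(Y)-\kappa\,\tau(XY),\qquad
\tau(X\zeta)\,\tau(Y\zeta)\to\kappa\big(\tau(XY)-\tau(X)\tau(Y)\big).
\end{equation}
A connected graph thus gives products of traces of length at least two, with coefficients polynomial in $\kappa$. The planar limit is $\kappa=0$ \cite{tH74}.

On the Moyal space, a planar graph with one broken face differs from the corresponding commutative graph only by a phase which depends on the external momenta \cite{GAO,filk}. Hence the single trace terms at $\kappa=0$, with the matrix product read as a Moyal product, form the planar sector of non-commutative Yang-Mills theory. The counterterms are the same. From now on we use the matrix language.

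\subsection{Dimensional renormalization}

We work in the Landau gauge. The antighost enters the vertices only through $K_\mu+\partial_\mu\bar c$, so a ghost line is a contraction of $c$ with $K_\mu$. We restrict all Schwinger parameters to $[0,t]$. With $\chi=e^{-tp^2}$ and the usual projectors $\Pi_T,\Pi_L$, the propagator $P$ has the components
\begin{align}
P_{\mu\nu}&=\int_0^td\alpha\,e^{-\alpha p^2}(\delta_{\mu\nu}-\alpha p_\mu p_\nu)
=\Big(\frac{1-\chi}{p^2}\,\Pi_T+t\chi\,\Pi_L\Big)_{\mu\nu},\nonumber\\
P_\mu&=ip_\mu\int_0^td\alpha\,e^{-\alpha p^2}=ip_\mu\frac{1-\chi}{p^2}.
\end{align}
This is an infrared cutoff. We take two groups of results from the literature.

\medskip\noindent
{\bf (R1)} \cite{tHV,BM,BD,collins}. An amplitude is defined by its parametric representation and by continuation in $D$. After a decomposition into Hepp sectors, it is a finite sum of meromorphic functions of $D$ times absolutely convergent integrals of ${\cal P}(p)e^{-q(p)}$. Here the polynomial ${\cal P}$ and the quadratic form $q\ge0$ have bounded coefficients. Numerators may be cancelled against propagators, and a loop without propagator is zero. The MS counterterms make every amplitude regular at $\e=0$. They are determined by the integrand near the points where all the parameters of a subgraph vanish. They are therefore independent of $t$, and are those of the massless theory.

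\medskip\noindent
{\bf (R2)} \cite{tHV,GWP,collins}. In the MS scheme the action with its counterterms is
\begin{equation}
\label{bare}
S=\Sigma\big(Z_AA,\;Z_cc,\;K,\;Z_AZ_c^{-1}L;\;g_0\big),\qquad
g_0^2=8\pi^2\mu^\e\lambda Z_\lambda ,
\end{equation}
where $\lambda=g_{YM}^2N/16\pi^2$ is the renormalized coupling. Let a dot denote $-\mu\,d/d\mu$ at fixed $g_0$. Then
\begin{equation}
\label{MS}
\dot\lambda=\lambda\big(\e+B(\lambda)\big),\qquad B(\lambda)=\tfrac{22}{3}\lambda+O(\lambda^2).
\end{equation}
The formal series $B$, $\gamma^{MS}_A=\dot Z_A/Z_A$ and $\gamma^{MS}_c=\dot Z_c/Z_c$ do not depend on $\e$. The beta function in four dimensions is $-\lambda B(\lambda)$.

\subsection{The effective action}

Let $S$ be of the form (\ref{bare}), with any series $Z_A,Z_c=1+O(g_0^2)$. Its effective action $W$ is defined by
\[
e^{-N^2W(\Phi)}=\big\langle e^{-N^2(S-\Sigma_2)(\Phi+\zeta)}\big\rangle ,
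\]
where $\zeta$ is contracted with $P$ and vacuum graphs are dropped.

For a propagator $C$, let $\Delta_CW$ be the sum of the contractions of two legs of $W$. By (\ref{colour}) it has the form $\Delta_C^0W+\kappa\Delta_C^1W$. Let $\{W,W'\}_C$ be $N^2$ times the sum of the contractions of a leg of $W$ with a leg of $W'$. A variation $\delta P=C$ changes $W$ by
\[
\cH_CW=\tfrac12\Delta_CW-\tfrac12\{W,W\}_C .
\]
We denote by $\Delta_\chi$ and $(\,,)_\chi$ the Batalin-Vilkovisky operator and the antibracket with a factor $\chi$ in the pairing. They are contractions of the same two kinds.

\begin{lemma}
\label{lem:id}
The following identities hold at each order.

(i) At fixed $S$ one has $2t\,\partial_tW=\cH_{\dot P}W$, with $\dot P=2t\,\partial_tP$.

(ii) A variation $\delta\log Z_A=\gamma_A$, $\delta\log Z_c=\gamma_c$ changes $W$ by
\begin{equation}
\cR_\gamma W=2\gamma_A\Sigma_A+\gamma_c\Sigma_c+\Lambda_\gamma W+\cH_{X_\gamma}W .
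\end{equation}
The propagator $X_\gamma$ has the components $2\gamma_A\chi\big(\frac{1-\chi}{p^2}\Pi_T+t\Pi_L\big)$ and $\gamma_c\chi P_\mu$. The operator $\Lambda_\gamma$ acts on one leg at a time. On a leg $A,c,K,L$ it gives respectively the factor
\[
\gamma_A\big(1-2(1-\chi)\Pi_T\big),\qquad\gamma_c\chi,\qquad
-\gamma_c(1-\chi)\Pi_L,\qquad\gamma_A-\gamma_c .
\]

(iii) $W$ satisfies the master equation
\begin{equation}
\label{master}
\cM(W):=\delta_0W+\tfrac12(W,W)_\chi-\Delta_\chi W=0 .
\end{equation}
\end{lemma}
\pf For (i), differentiate the upper limits of the parametric integrals.

In (ii) the variation of $S-\Sigma_2$ has two parts. The first counts the half-lines at the vertices. It gives a constant on each external leg, and $2\gamma_AP_{\mu\nu}$ or $\gamma_cP_\mu$ on each internal line. The second is the new vertex $2\gamma_A\Sigma_A+\gamma_c\Sigma_c$. It stands alone, or on an external leg, or on an internal line. The Hessian of $\Sigma_2$ times $P$ is $(1-\chi)\Pi_T$ on $A$, $1-\chi$ on $c$ and $(1-\chi)\Pi_L$ on $K$. Adding the two parts gives the formula.

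The same three products show that the commutator of $\delta_0$ with $\frac12\Delta_P$ is the Batalin-Vilkovisky operator with the factor $1-\chi$. Therefore $\cM(W)$ is the sum of the graphs with one insertion of $\frac12(S,S)$ or of the contraction without propagator. The first vanishes for (\ref{bare}), and the second vanishes by (R1). \qed

Equation (\ref{master}) is the form taken by the Slavnov-Taylor identities when only the modes above the scale $t^{-1/2}$ have been integrated out.

\section{Parametric representation of the effective vertices}
\label{sec:par}

We now set $t=1$. A term of $W$ with $n$ legs is a product of traces integrated against a kernel $k(p,e)$. The momenta $p_1,\dots,p_n$ are real and sum to zero. Each vector leg carries a complex polarization $e_j$, and $k$ is linear in each $e_j$. The kernel is a function of the scalar products, so these vectors may be taken in any dimension. Kernels are symmetrized according to the symmetries of the product of traces.

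\subsection{Atoms}

Fix an integer $r\ge2$, and let ${\cal U}=\{z:\ |\arg(z+1)|<\pi/3\}$.

\begin{definition}
Let $q(p,e)$ be a complex linear combination of the scalar products of the $p_j$ and the $e_j$. It is \emph{admissible} if, for real $p$, complex $e$ and both signs,
\begin{equation}
\label{adm}
\re\big[(1\pm i)\,q(p,e)\big]\ge-E(p,e),\qquad
E=\tfrac1{16}\sum_jp_j^2+\sum_j|e_j|^2 .
\end{equation}
Its \emph{size} $R(q)$ is the maximum of $|q(p,0)|$ when a unit momentum enters by one leg and leaves by another.

A \emph{multiplier} is a factor $m(p_j^2)$ on a scalar leg, or $m_T(p_j^2)\Pi_T+m_L(p_j^2)\Pi_L$ with $m_T(0)=m_L(0)$ on a vector leg. These functions are bounded and holomorphic on ${\cal U}$, and the norm of the multiplier is their supremum.

An \emph{atom} is the part of $(1+R(q))^{-r}e^{-q}$ which is linear in each $e_j$, with $q$ admissible, and with a multiplier of norm at most one applied to each leg. It is \emph{pure} if all these multipliers are $1$.

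The norm $\|k\|$ is the infimum of the total variations of the complex measures which represent $k$ as an integral of atoms.
\end{definition}

By Cauchy's inequality, $|k|\le\|k\|\exp(n+\frac1{16}\sum p_j^2)$ for unit polarizations. The kernels of finite norm form a Banach space. A polynomial times $e^{-q}$, with $q(p)\ge0$, has finite norm, since it is a Cauchy integral over small changes of $q$. By (R1), every amplitude is thus a meromorphic function of $\e$ with values in this space.

We call a propagator \emph{soft} if its components are sums of terms $e^{-p^2}f(p^2)$ times $1$, $p_\mu$, $\delta_{\mu\nu}$ or $p_\mu p_\nu$, with $f$ holomorphic and polynomially bounded on ${\cal U}$. The propagators $\dot P$ and $X_\gamma$ and the pairing $\chi$ are soft. The factors in $\Lambda_\gamma$ are multipliers.

For such an $f$, for $\eta>0$ and $z\ge0$, one has
\begin{equation}
\label{laplace}
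e^{-\eta z}f(z)=\int e^{-\alpha z}\,\hat f(d\alpha),\qquad\arg\alpha=\pm\pi/4 ,
\end{equation}
where the moments of $|\hat f|$ are controlled by the bound on $f$. To see this, write Cauchy's formula for the left hand side on the two rays $z'=-\frac12+{\mathbb R}_+e^{\pm i\pi/3}$. Then insert $(z-z')^{-1}=\int e^{-\alpha(z-z')}d\alpha$, integrated along $\arg\alpha=\pm\pi/4$. On these rays $|e^{\alpha z'}|\le e^{-|\alpha|/3}$.

The first lemma says that a line costs a constant, however many legs there are.

\begin{lemma}
\label{lem:line}
Let $C$ be soft and $|\e|\le1$. Contracting two given legs of a kernel with $C$, in dimension $D$, is a bounded linear map. Contracting given legs of two kernels is a bounded bilinear map. The bounds are independent of the number of legs, and the maps are holomorphic in $\e$.
\end{lemma}
\pf It is enough to treat atoms. Let $\ell$ be the momentum of the line. The product of $C$ and of the two multipliers is again soft. By (\ref{laplace}) it is a superposition of terms $e^{-(\alpha+1/2)\ell^2}$ times $1$, $\ell_\mu$, $\delta_{\mu\nu}$ or $\ell_\mu\ell_\nu$.

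To contract $\ell_\mu$ with a leg, set the polarization equal to $\xi\ell$ and extract the coefficient of $\xi$ by a Cauchy integral on $|\xi|=1/4$. To contract $\delta_{\mu\nu}$, set the two polarizations equal to $\xi w$ and $\xi'\bar w$ and extract the coefficient of $\xi\xi'$ in the same way. Then integrate over $w=w_1+iw_2$ with the weight $\pi^{-D}e^{-|w|^2}$.

Let $y$ collect the real vectors to be integrated. These are $\ell$ if the line closes a loop, and $w_1,w_2$ if they occur. The contracted legs contribute at most $\ell^2/4+|w|^2/8$ to $E$. So the total exponent $\tilde q$ obeys
\begin{equation}
\label{tildeq}
\re\big[(1\pm i)\,\tilde q\big]\ge\tfrac14|y|^2-E ,
\end{equation}
where $E$ now refers to the remaining legs.

Let $M$ be the matrix of $\tilde q$ in the variables $y$. It has order at most $3$. Up to powers of $2\pi$ and $\pi$, the integral is $(\det M)^{-D/2}e^{-q'}$, where $q'$ is the stationary value of $\tilde q$ in $y$. By (\ref{tildeq}) the eigenvalues of $M$ have modulus at least $1/4$ and argument at most $\pi/4$. Hence the prefactor is bounded and holomorphic in $D$.

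Consider a quadratic polynomial $Q(y)$ whose quadratic part has a positive definite real part. The real part of its stationary value is at least $\min\re Q$. This follows from $|\int e^{-TQ}|\le\int e^{-T\re Q}$ as $T\to\infty$. Applied to $Q=(1\pm i)\tilde q$, it shows that $q'$ is admissible.

To bound its size, note that $H=\re\tilde q+2E$ is a non-negative form. It dominates the real and the imaginary part of $\tilde q$ in absolute value, and it equals $\re M$ on the variables $y$. The Cauchy-Schwarz inequality then gives $|q'|\lesssim H|_{y=0}$. Evaluating on a unit momentum we get
\[
R(q')\lesssim1+|\alpha|+R(q_1)+R(q_2),
\]
with a single $R(q)$ in the case of a loop. Thus $(1+R(q'))^r$ is bounded by a constant times the product of the initial weights and of $(1+|\alpha|)^r$. This proves the bounds.

Finally, the result does not depend on the chosen integral of atoms. For large integer $D$ it is an ordinary integral of the kernel. As a function of $D$ it is holomorphic for $\re D>0$, with growth at most $\exp(\mathrm{const}\,\re D+\frac{3\pi}8|\mathrm{Im}\,D|)$. By Carlson's theorem it is determined by these integer values. \qed

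\begin{lemma}
\label{lem:taylor}
For $\sigma\ge1$ one has $\|k(\cdot/\sigma)\|\le\|k\|$, where only the momenta are dilated. For $j\le2r$, the Taylor polynomial $T_jk$ of degree less than $j$ at zero momentum is a bounded linear function of $k$, and
\begin{equation}
\label{gain}
\|(k-T_jk)(\cdot/\sigma)\|\le\mathrm{const}(n)\,\sigma^{-j}\|k\| .
\end{equation}
\end{lemma}
\pf A dilation preserves (\ref{adm}) and decreases $R(q)$. It does not increase the norm of a multiplier, because ${\cal U}$ is convex and contains $0$. This proves the first claim.

In the rest of the proof the constants depend on $n$. We may rescale the polarizations, at the cost of such a constant. The form $q(p/2,e/2)$ satisfies (\ref{adm}) with $E/4$. Write each multiplier as $m_T\delta_{\mu\nu}+m_1p_\mu p_\nu$, and expand $m_T$ and $m_1$ by (\ref{laplace}) with a small $\eta$. The factors $e^{\eta p_j^2}$ and the Cauchy integrals for $p_\mu p_\nu$ fit in the margin $3E/4$. So an atom dilated by $2$ is a bounded superposition of pure atoms, and it suffices to treat those.

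Let $R=R(q)$. Rotating the phase of $e$ in (\ref{adm}) gives $|q(0,e)|\le\sum|e_j|^2/\sqrt2$. The Cauchy-Schwarz inequality for the non-negative form $\re q+2E$ gives $|q(p,0)|\lesssim(1+R)|p|^2$. It bounds the mixed terms by a constant times $(1+R)^{1/2}|p||e|$. Therefore $q(\xi p,e/2)$ is admissible, of size at most one, for all complex $\xi$ with $|\xi|\le\xi_0=\eta(1+R)^{-1/2}$, if $\eta$ is small.

By Cauchy's formula in $\xi$, the Taylor term of degree $i$ of the atom has norm $O((1+R)^{i/2-r})$. If $\sigma\ge2/\xi_0$, the same formula bounds the dilated remainder by $O(\sigma^{-j}(1+R)^{j/2-r})$. If $\sigma<2/\xi_0$, the dilated atom has norm at most $(1+R/\sigma^2)^r(1+R)^{-r}=O(\sigma^{-2r})$. The dilated Taylor terms are then $O(\sigma^{-2r})$ as well. \qed

\subsection{The sum over the legs}

Let $W_n$ be the part of $W$ with $n$ legs. Its norm is the sum over its terms of $\|k\|\prod_i(n_i+1)^{-2}$, where the $n_i$ are the lengths of the traces. For $\rho\ge1$ we define two Banach spaces $\cB\subset\cB_-$ by
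\begin{equation}
\|W\|=\sup_nn^5\rho^n\|W_n\|,\qquad\|W\|_-=\sup_nn^4\rho^n\|W_n\| .
\end{equation}

Let $d$ be the sum of the dimensions of the legs of a term. The dimension of a monomial is $d$ plus its degree in the momenta. Let $\cT$ be the Taylor projection on the monomials of dimension at most $4$. We call $W$ \emph{irrelevant} if $\cT W=0$. The scaling generator $\cD$ is defined by
\[
(e^{\sigma\cD}k)(p,e)=e^{(4-d)\sigma}k(e^{-\sigma}p,e).
\]

\begin{proposition}
\label{prop:bounds}
Let $C$ be soft. With constants independent of $\rho$,
\begin{gather}
\|\Delta^0_CW\|_-\lesssim\rho^{-2}\|W\|,\qquad
\|\Lambda_\gamma W\|_-\lesssim|\gamma|\,\|W\|,\nonumber\\
\|\{W,W'\}_C\|_-\lesssim\rho^{-2}\|W\|\,\|W'\| .
\label{bounds}
\end{gather}
The operator $\Delta_C^1$ is bounded from $\cB$ to the same space with any smaller $\rho$. For a bounded continuous family of irrelevant $\Psi_\sigma\in\cB_-$,
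\begin{equation}
\label{green}
\Big\|\int_0^\infty e^{\sigma\cD}\Psi_\sigma\,d\sigma\Big\|
\lesssim\sup_{\sigma\ge0}e^{-\sigma/5}\|\Psi_\sigma\|_- .
\end{equation}
In particular $\cD$ has a bounded inverse from the irrelevant part of $\cB_-$ to that of $\cB$.
\end{proposition}
\pf By Lemma \ref{lem:line} it remains to count the contractions in (\ref{colour}). The operator $\Delta^0_C$ splits a trace of length $m$ into lengths $j$ and $m-2-j$, in at most $m$ ways for each $j$. Since
\[
\sum_j(j+1)^{-2}(m-1-j)^{-2}\lesssim(m+1)^{-2},
\]
we get $\|\Delta^0_CW_n\|\lesssim n\|W_n\|$. This is the only place where planarity is used. The operator $\Lambda_\gamma$ also costs a factor $n$.

Two traces of lengths $m,m'$ can be contracted in $mm'$ ways. Their weight changes by at most a constant times $\min(m,m')^2$. Hence $\|\Delta_C^1W_n\|\lesssim n^4\|W_n\|$, and
\[
\|\{W_n,W'_{n'}\}_C\|\lesssim nn'\min(n,n')^2\,\|W_n\|\,\|W'_{n'}\| .
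\]
Now (\ref{bounds}) follows from $\sum_{n+n'=m+2}(nn')^{-4}\min(n,n')^2\lesssim m^{-4}$.

On irrelevant terms with $n$ legs, $e^{\sigma\cD}$ has norm $O(e^{-n\sigma/5})$. For $n\ge5$ this holds because $4-d\le-n/5$. For $n\le4$ it follows from Lemma \ref{lem:taylor}. Since $n\ge2$, the integration of $e^{-(n-1)\sigma/5}$ gains the factor $1/n$ needed in (\ref{green}). The integral is defined for step functions by dilating the atoms, and in general by a limit. \qed

\section{Gauge invariance and reduction of the flow}
\label{sec:red}

\subsection{The local terms}

Let $\cL$ be the space of polynomial terms of ghost number zero and dimension at most $4$. It is spanned by
\begin{gather*}
\Sigma_A,\quad\Sigma_c,\quad\tau(A^2),\quad\tau\big((\partial\cdot A)^2\big),\quad
\tau(K_\mu A_\mu c),\quad\tau(K_\mu cA_\mu),\quad\tau(Lc^2),
\end{gather*}
by the terms with three fields $A$ and one derivative, and by the single and double trace terms with four fields $A$. Let $z_A(W)$ and $z_c(W)$ be the coefficients of $\Sigma_A$ and $\Sigma_c$ in $\cT W$. Let $z_g(W)$ be the coefficient of $\tau(K_\mu A_\mu c)$, normalized by $z_g(\Sigma_3)=1$. Let $\cL'\subset\cL$ be the subspace $z_A=z_c=z_g=0$.

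\begin{lemma}
\label{lem:inj}
$\delta_0\Sigma_3=0$, and $\delta_0$ is injective on $\cL'$.
\end{lemma}
\pf The first claim is the order $g$ of $(\Sigma,\Sigma)=0$. Let $x\in\cL'$ with $\delta_0x=0$. The terms $\tau(K_\mu cA_\mu)$ and $\tau(Lc^2)$ contribute to $\delta_0x$ multiples of $\tau(K_\mu c\,\partial_\mu c)$ and $\tau(K_\mu\partial_\mu(c^2))$. These are independent and have no other origin. So $x$ depends only on $A$.

The equation $\delta_0x=0$ now says that each kernel vanishes for $e_j=p_j$. The term with two legs is then a multiple of $\Sigma_A$, hence zero. With three or four legs, expand to first order in $p_j$. This shows that the kernel vanishes at $p_j=0$, for each $j$. It is either constant or linear in the momenta, so it is zero. \qed

We choose a linear map $\varpi$ from the polynomial terms of ghost number one, with at most four legs and of dimension at most $5$, to $\cL'$. We require that it preserves the number of legs and that $\varpi\delta_0=1$ on $\cL'$. We extend $\varpi$ to all terms of ghost number one by taking the corresponding Taylor part.

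\subsection{The normalized perturbation series}

From now on a series is called \emph{regular} if its coefficients are meromorphic in $\e$ and have no pole at $\e=0$. Define
\begin{equation}
\label{F}
\cF(W,\gamma)=\cD W+\e\sum_n\Big(\frac n2-1\Big)W_n+\cH_{\dot P}W+\cR_\gamma W .
\end{equation}

\begin{proposition}
\label{prop:formal}
A regular change of $Z_A$, $Z_c$ and of the coupling turns the MS effective action into a regular series $W=g\Sigma_3+O(g^2)$ such that
\begin{equation}
\label{system}
z_A(W)=z_c(W)=0,\quad z_g(W)=g,\quad\cM(W)=0,\quad\dot g\,\partial_gW=\cF(W,\gamma).
\end{equation}
Here $g^2=8\pi^2\lambda+O(\lambda^2)$ is a regular series in $\lambda$, and $\dot g$ is given by (\ref{MS}). Moreover $\gamma=\gamma^{MS}+\dot\theta$, for a regular series $\theta(\lambda,\e)$.
\end{proposition}
\pf By (R1) and (R2), the MS effective action at $\mu=t=1$ is regular. Each of its orders has finitely many legs. Multiply $Z_A$ and $Z_c$ by $e^{\theta_A}$ and $e^{\theta_c}$, where $\theta$ is a regular series in $\lambda$ without constant term. By Lemma \ref{lem:id} (ii), the new effective action is obtained by solving $\partial_\vartheta W=\cR_\theta W$ for $0\le\vartheta\le1$. This is done order by order, and it preserves regularity by Lemma \ref{lem:line}.

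To leading order $z_A$ changes by $2\theta_A$ and $z_c$ by $\theta_c$. So the conditions $z_A=z_c=0$ determine a regular $\theta$. We then take $z_g(W)$ as the new coupling $g$.

Now fix $g_0$, and repeat this at each scale $t=e^{2s}$ with $\mu=e^{-s}$. Measure momenta and fields in units of $\mu$, so that a dot is $d/ds$. By dimensional analysis the effective action at the scale $s$ is $W(g_s)$. The change of units gives the first two terms of (\ref{F}). Lemma \ref{lem:id} gives the other two, and the master equation. \qed

\subsection{Reduction to one coupling}

We set $\kappa=0$ and consider (\ref{system}) as a system of equations in $\cB$. Write
\[
W=g\Sigma_3+x+u,\qquad x\in\cL',\quad u\mbox{ irrelevant}.
\]
All the maps below are holomorphic near the origin, by Proposition \ref{prop:bounds}.

By Lemma \ref{lem:inj}, the equation $\varpi\cM(W)=0$ reads
\[
x=\varpi\Big(\Delta_\chi u-\tfrac12(W,W)_\chi\Big).
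\]
Indeed $\delta_0u$ has no Taylor term of dimension at most $5$, and $\Delta_\chi$ vanishes on $\cL$ because the fields are traceless. The implicit function theorem gives $x=x(g,u,\e)$. One has $x(g,0,\e)=O(g^2)$, and the linear term in $u$ has norm $O(\rho^{-2})$. Note that this fixes the gluon mass as well.

Next, the equations $z_A(\cF)=z_c(\cF)=0$ are affine in $\gamma$, with matrix $\mathrm{diag}(2,1)+O(\|W\|)$. They give $\gamma=\gamma(g,u,\e)$. Of the other components of the flow equation we keep only
\begin{equation}
\label{reduced0}
\dot g=z_g(\cF),\qquad\dot u=(1-\cT)\cF=:\cD u+\Psi^0(g,u,\e).
\end{equation}
The map $\Psi^0$ takes its values in $\cB_-$. At $u=0$ one has $\Psi^0=O(g^2)$ and $z_g(\cF)=\frac\e2g+O(g^2)$. The derivative of $\Psi^0$ in $u$ at the origin comes from $\Delta^0_{\dot P}$ alone, so its norm is $O(\rho^{-2})$.

All these equations are invariant under $\Phi\to-\Phi$, $g\to-g$. We split $u$ according to the parity of the number of legs, and put
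\[
a=g^2,\qquad u=a\,v^{\rm even}+g\,a\,v^{\rm odd}.
\]
By parity, (\ref{reduced0}) becomes
\begin{equation}
\label{reduced}
\dot a=a\big(\e+a\,b(a,v,\e)\big),\qquad\dot v=\cD v+\Psi(a,v,\e).
\end{equation}
On any bounded set of $v$, the maps $b$ and $\Psi$ are holomorphic for small $a$ and $\e$.

The map $\Psi(0,v,0)$ is affine in $v$. Its linear part is the sum of $D_u\Psi^0(0)$ and of a bounded map from even to odd terms. We first choose $\rho$ large. We then give $v^{\rm odd}$ a small weight in both norms. The constant in (\ref{green}) is affected by neither choice. So the Lipschitz constant of $\Psi$ in $v$ can be made as small as we wish, for small $a$ and $\e$. In particular $\cD+D_v\Psi$ is invertible. Let $\bar v$ be the solution of $\cD\bar v+\Psi(0,\bar v,0)=0$.

The series of Proposition \ref{prop:formal} satisfies all the equations that we have used. It therefore gives a formal power series $v(a,\e)$, with coefficients in $\cB$, such that
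\begin{equation}
\label{invariance}
a\big(\e+a\,b(a,v,\e)\big)\,\partial_av=\cD v+\Psi(a,v,\e).
\end{equation}
Its constant term is $\bar v$. Comparing the first equation (\ref{reduced}) with (\ref{MS}) gives
\begin{equation}
\label{b0}
b_0:=b(0,\bar v,0)=\frac{11}{12\pi^2}>0 .
\end{equation}

\section{Convergence of the dimensional renormalization}
\label{sec:conv}

\subsection{The beta function}

\begin{theorem}
\label{thm:beta}
There is $\lambda_1>0$ with the following property. For every $h\ge0$, the coefficients of $N^{-2h}$ in the MS series $B(\lambda)$, $\gamma_A^{MS}(\lambda)$ and $\gamma_c^{MS}(\lambda)$ of pure Yang-Mills theory converge for $|\lambda|<\lambda_1$. In particular, the beta function of the planar sector has a non-zero radius of convergence.
\end{theorem}
\pf We first take $\kappa=0$. Define two formal series in $\e$ by
\begin{equation}
\label{fixed}
B(\lambda_*)=-\e,\qquad\omega=\lambda_*B'(\lambda_*)=-\e+O(\e^2).
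\end{equation}
They are the fixed point of (\ref{MS}) and the derivative of the vector field there. The change of variable from $\lambda$ to $a$ is regular. It sends $\lambda_*$ to a formal fixed point $a_*=O(\e)$, and it does not change $\omega$.

\medskip\noindent
{\bf I.} Substitute $a=a_*(\e)$ in (\ref{invariance}). The left hand side vanishes, and $v_*=v(a_*,\e)$ obeys
\begin{equation}
\label{ift1}
\cD v_*+\Psi(a_*,v_*,\e)=0,\qquad\e+a_*\,b(a_*,v_*,\e)=0 .
\end{equation}
Apply $\cD^{-1}$ to the first equation. This gives a holomorphic system in a Banach space. At $(a,v,\e)=(0,\bar v,0)$ its derivative in $(a,v)$ is triangular. It is invertible, because $\cD+D_v\Psi$ is invertible and $b_0\ne0$. By the implicit function theorem the system has a holomorphic solution, and its formal solution is unique. Hence $a_*(\e)$ and $v_*(\e)$ converge.

\medskip\noindent
{\bf II.} Differentiate (\ref{invariance}) in $a$ before the substitution. With $v'=\partial_av(a_*,\e)$ we get
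\begin{equation}
\label{ift2}
\omega v'=\cD v'+D_v\Psi\,v'+\partial_a\Psi,\qquad
\omega=a_*\big(b+a_*\partial_ab+a_*D_vb\,v'\big).
\end{equation}
The coefficients are evaluated at the fixed point, so they are holomorphic in $\e$. At $\e=0$ the derivative in $(v',\omega)$ is again triangular and invertible. Hence $\omega(\e)$ converges.

\medskip\noindent
{\bf III.} We now use that $B$ does not depend on $\e$. Differentiating the first equation (\ref{fixed}) gives $d\log\lambda_*/d\e=-1/\omega$. Therefore
\begin{equation}
\label{recon}
\lambda_*(\e)=-\frac{3\e}{22}\,
\exp\Big[-\int_0^\e\Big(\frac1{\omega(\e')}+\frac1{\e'}\Big)d\e'\Big].
\end{equation}
This series converges, and $-B$ is its inverse function. So $B$ converges. At the fixed point $\dot\theta=0$, so that $\gamma^{MS}(\lambda_*)=\gamma(g_*,u_*,\e)$. The right hand side is even in $g_*$, hence holomorphic in $\e$. So $\gamma^{MS}$ converges too.

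\medskip\noindent
{\bf IV.} Finally, treat $\kappa$ as a formal variable. The reduction of section \ref{sec:red} and the systems (\ref{ift1}), (\ref{ift2}) keep their form, with $\Delta^0+\kappa\Delta^1$ in place of $\Delta^0$. The preceding estimates hold on one neighbourhood of the origin for all radii in $[\rho,2\rho]$.

In each system, the coefficient of $\kappa^h$ solves a linear equation whose operator is the one inverted at $\kappa=0$. Its right hand side is built from the lower coefficients and from $\Delta^1$ applied to them. By Proposition \ref{prop:bounds} and induction, this coefficient is holomorphic on the same neighbourhood, with values in the space of radius $(1+2^{-h})\rho$. Formula (\ref{recon}) and the inversion of $\lambda_*$ are then carried out order by order in $\kappa$, on disks which do not depend on $h$. \qed

\subsection{Other anomalous dimensions}

Let $O_1,\dots,O_m$ be a basis of the integrated local operators of ghost number zero, with a given dimension $d$ and a given number of free Lorentz indices. We write them in the variables $g_0Z\Phi$. They mix under MS renormalization, with an anomalous dimension matrix $\Gamma(\lambda)=O(\lambda)$. The anomalous dimensions of gauge invariant operators, such as the gluon operators of twist two, are eigenvalues of these matrices \cite{JL}.

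\begin{theorem}
\label{thm:op}
At $\kappa=0$, every eigenvalue of $\Gamma(\lambda)$ is a convergent Puiseux series.
\end{theorem}
\pf Contract the free indices with additional polarization vectors, and include these in $E$. Section \ref{sec:par} is unchanged. Take $r>d$, and take $\rho$ large depending on $d$.

Let $W_i$ be the first order variation of $W$ when the renormalized operator $O_i$ is added to $S$. It is a regular series, by the proof of Proposition \ref{prop:formal}. The $W_i$ are linearly independent over the Puiseux series, because the part of dimension $d$ of the leading term of $W_i$ is a multiple of $O_i$. Differentiating the flow equation, at fixed $\gamma$, gives
\[
D_W\cF\;W_i=(D-d)W_i+\dot g\,\partial_gW_i-\sum_j\Gamma_{ij}W_j ,
\]
where this equation fixes the sign convention for $\Gamma$.

Go to the fixed point, where $\dot g=0$, and use $g_*$ as the variable. An eigenvalue $\nu$ of $-\e-\Gamma(\lambda_*)$ gives a non-zero formal Puiseux series $w$ with
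\[
\big(\cD-(4-d)+{\cal A}(g_*)\big)w=\nu w .
\]
Here ${\cal A}=D_W\cF-\cD$ maps $\cB$ to $\cB_-$. It is holomorphic by the proof of Theorem \ref{thm:beta}, and small by (\ref{bounds}).

By Lemma \ref{lem:taylor}, as in (\ref{green}), the operator $\cD-(4-d)$ is invertible on the complement of the monomials of dimension $d$. So $w$ is determined by its component $w_d\ne0$ on these monomials, and $\nu w_d=J(g_*,\nu)w_d$ for a holomorphic finite matrix $J$. The operator ${\cal A}(0)=\frac12\Delta^0_{\dot P}$ lowers the dimension of polynomials, so $J(0,\nu)=0$.

Thus $\nu$ is a formal root of the convergent series $\det(\nu-J)$, which equals $\nu^m$ at $g_*=0$. By the theorems of Weierstrass and Puiseux it converges. Since $\lambda_*$ is a convergent and invertible series in $g_*^2$, the claim follows. \qed

The scalar model needs no master equation.

\begin{proposition}
\label{prop:scalar}
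The MS beta function of the planar sector of the $\Phi^{\star4}_4$ model without harmonic term has a non-zero radius of convergence.
\end{proposition}
\pf Take a traceless Hermitian field with the potential $\frac{g_1}4\tau(\phi^4)+\frac{g_2}4\tau(\phi^2)^2$, at $\kappa=0$. In a single trace graph, a double trace vertex carries a massless tadpole and contributes no counterterm. So $\dot g_1=g_1(\e+B(g_1))$, and $B$ is the series in question.

The one loop pole is proportional to the trace of the square of the Hessian of the potential. This is
\[
2g_1^2\,\tau(\phi^4)+\big(3g_1^2+4g_1g_2+g_2^2\big)\,\tau(\phi^2)^2 .
\]
Hence there is a formal fixed point proportional to $\e\,(1,-1+i\sqrt2)+O(\e^2)$. Its exponents are $-\e$ and $-i\sqrt2\,\e$ to leading order.

Normalize the kinetic term of $W$ as in Proposition \ref{prop:formal}, and take its two local quartic coefficients as couplings. Put all the other terms in $u$. This includes the mass term, on which $\cD=2$ is invertible. The stationary equation for $u$ has a holomorphic solution. After inserting it, the equations for the two couplings agree with the one loop equations up to third order in the couplings and $\e$. Rescale the couplings by $\e$. Since both exponents are non-zero, the implicit function theorem shows that the fixed point converges.

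Eliminate $u$ from the linearized flow. The exponents become formal roots of $\det(\omega-J(\e,\omega))$, with $J$ holomorphic and $J(0,\omega)=0$. So they converge, as in Theorem \ref{thm:op}. One of them is $g_1B'(g_1)$, and part {\bf III} above applies. \qed

\subsection{Removing the regularization}

We return to Yang-Mills theory. The series (\ref{invariance}) need not converge at $\e=0$, since there the coupling runs. It can nevertheless be summed, by taking $\e\to0$ after the summation.

\begin{theorem}
\label{thm:four}
Let $\kappa=0$. There are $a_1,\e_1>0$ and functions $W(g,\e)\in\cB$ and $\gamma(g,\e)$, holomorphic for $\re g^{-2}>1/a_1$ and continuous in $\e\in[0,\e_1]$, with the following properties.

(i) For $\e>0$ the series of Proposition \ref{prop:formal} converges for $|g|^2<\e/(2b_0)$, and $W(g,\e)$ is the analytic continuation of its sum.

(ii) For all $\e\in[0,\e_1]$, and in particular in four dimensions, $W$ satisfies all the equations (\ref{system}), with $\dot g=z_g(\cF)$.

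(iii) The renormalized perturbation series is the asymptotic expansion of $W(g,0)$.

(iv) At $\e=0$, the trajectory through any $g$ with $0<g^2<a_1$ exists for all $s\le0$, and $g_s^2\sim12\pi^2/(11|s|)$ as $s\to-\infty$.
\end{theorem}
\pf Let ${\cal O}_\e$ be the union of the two disks $\re a^{-1}>1/a_1$ and $|a|<\e/(2b_0)$. Choose a small closed ball around $\bar v$, then $a_1$ and $\e_1$, so that $|b-b_0|\le b_0/10$ for $v$ in the ball and $a\in{\cal O}_\e$.

Let $v_s$, $s\le0$, be a continuous path in the ball. Solve the first equation (\ref{reduced}) backwards, starting from $a\in{\cal O}_\e$ at $s=0$. It reads
\begin{equation}
\label{inverse}
-\frac d{ds}\,a_s^{-1}=\e\,a_s^{-1}+b .
\end{equation}
As $s$ decreases, $\re a_s^{-1}$ increases in the first disk and $|a_s|$ decreases in the second. So $a_s$ stays in ${\cal O}_\e$. Define a new path by
\[
\tilde v_s=\int_0^\infty e^{\sigma\cD}\,\Psi(a_{s-\sigma},v_{s-\sigma},\e)\,d\sigma .
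\]
By (\ref{green}) and the smallness of the Lipschitz constant of $\Psi$, this path is continuous and lies in the ball.

We use the distance $\sup_se^{s/5}\|\delta v_s\|$ between paths. For two paths,
\[
|\delta\dot a_s|\lesssim(a_1+\e_1)\,|\delta a_s|+(a_1+\e_1)^2\,\|\delta v_s\| .
\]
So $\sup_se^{s/5}|\delta a_s|$ is at most a small multiple of their distance. By (\ref{green}), the map $v\mapsto\tilde v$ is then a contraction. Its fixed point is holomorphic in $a$, and continuous in $\e$ down to $\e=0$.

Let $v(a,\e)$ be the value of this path at $s=0$. By uniqueness $v_s=v(a_s,\e)$, so that $v(a,\e)$ solves (\ref{invariance}). The maps of section \ref{sec:red} then define $W$ and $\gamma$.

For $\e>0$ the function $v$ is holomorphic at $a=0$. Equation (\ref{invariance}) determines its Taylor coefficient of order $j$ by the inversion of $j\e-\cD-D_v\Psi$. This operator is invertible by (\ref{green}), since $j\e\ge0$. The Taylor series is therefore the perturbation series, whose possible poles at these values of $\e$ are removable. This proves (i).

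So far we have imposed only some of the equations (\ref{system}). Each of the others, evaluated on given legs and momenta, is a holomorphic identity in $a$, after division by $g$ if the number of legs is odd. For $\e>0$ it holds to all orders at $a=0$, by Proposition \ref{prop:formal}. It therefore holds on the connected set ${\cal O}_\e$. By continuity it holds at $\e=0$. This proves (ii).

Now let $\e=0$, and let $v^M(a)$ be the perturbation series truncated at order $M$. It solves (\ref{invariance}) up to $O(a^{M+1})$. By (\ref{inverse}), $|a_s|\le2|a|$ for $s\le0$. For small $a$, the difference $v_s-v^M(a_s)$ thus solves an equation with linear part $\cD$, a perturbation with small Lipschitz constant, and a source $O(a^{M+1})$. By (\ref{green}) it is $O(a^{M+1})$, which proves (iii).

Finally, (\ref{inverse}) gives $a_s\to0$. Then $b\to b_0$ along the trajectory, and (iv) follows from (\ref{inverse}) and (\ref{b0}). \qed

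At $\e=0$ one may restrict all vectors to ${\mathbb R}^4$. The contractions in (\ref{system}) are then ordinary, absolutely convergent integrals, and the kernels with $n$ legs are bounded by $(\mathrm{const})^n\exp(\frac1{16}\sum p_j^2)$.

\section{Conclusion and perspectives}
\label{sec:concl}

We have shown that the dimensional renormalization of planar Yang-Mills theory converges in two senses. Its renormalization group functions are holomorphic at zero coupling, so they have no renormalons. Its effective action, summed below four dimensions, has a gauge invariant limit which describes all the scales at which the coupling is small.

This is not a construction of a Yang-Mills measure. We have not integrated the infrared modes, and we have not summed over the genus. On the Moyal space our results concern the planar sector only. They say nothing about the non-planar graphs which carry the ultraviolet/infrared mixing, nor about the gauge actions with a harmonic term proposed in \cite{dGWW}. We have also not estimated the radius $\lambda_1$.

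Two extensions would need new ideas. The first is the addition of quarks, since Lemma \ref{lem:line} does not cover traces of Dirac matrices in non-integer dimension. The second concerns models with several independent couplings. Formula (\ref{recon}) recovers a function of one variable from a fixed point, and it does not give the beta functions of the model of \cite{GT} at a general frequency $\Omega$. Whether those converge remains open.

\end{document}
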